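# Simple C\*-algebras of arbitrary exponential rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simple unital C\*-algebra of infinite exponential rank and, for every integer $k\ge2$, one of exponential rank $k$ or $k+\varepsilon$. The examples are AH algebras with a unique trace. We also determine, to within one factor, how many exponentials are needed to approximate the null-homotopic unitaries of $C(X,M_n)$ for a compact $d$-manifold $X$. The answer is about $d/(2n-2)$. The lower bounds come from integrating a characteristic class over the circle, as in the construction of string classes by Murray and Vozzo. The upper bounds come from a discrete heat flow on $SU(n)$.

## 1. Introduction

Let $A$ be a unital C\*-algebra and let $U_0(A)$ be the identity component of its unitary group. Put
$$\operatorname{Exp}_k(A)=\{e^{ih_1}\cdots e^{ih_k}: h_j=h_j^*\in A\},$$
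so that $U_0(A)=\bigcup_k\operatorname{Exp}_k(A)$. The *exponential rank* $\operatorname{cer}(A)$ of Phillips and Ringrose [PR] takes values in the ordered set $1<1+\varepsilon<2<2+\varepsilon<\dots<\infty$. It is at most $k$ if $\operatorname{Exp}_k(A)=U_0(A)$, and at most $k+\varepsilon$ if $\operatorname{Exp}_k(A)$ is dense in $U_0(A)$. We write
$$\operatorname{acer}(A)=\inf\{k\ge1:\operatorname{Exp}_k(A)\text{ is dense in }U_0(A)\}.$$
Thus $\operatorname{acer}(A)=k<\infty$ means $\operatorname{cer}(A)\in\{k,k+\varepsilon\}$, and $\operatorname{acer}(A)=\infty$ means $\operatorname{cer}(A)=\infty$.

### Previous results

*Simple algebras.* The bound $\operatorname{cer}(A)\le1+\varepsilon$ is known for many classes, including:

- purely infinite simple algebras (Phillips [P1]);
- algebras of real rank zero (Lin [L1]);
- simple limits of direct sums of algebras $C(X,M_n)$ with $\dim X$ bounded (Phillips [P2]);
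- simple separable $\mathcal Z$-stable algebras of rational tracial rank at most one (Lin [L2]).

Whether a simple C\*-algebra can have large exponential rank is a question going back to the early 1990s; see the survey [P4] for the background. To my knowledge, no simple C\*-algebra with $\operatorname{cer}(A)>1+\varepsilon$ was known.

Chand and Robert [CR] obtained lower bounds on exponential *length* from vector bundle obstructions. Length bounds do not bound the rank from below, because the $h_j$ may have arbitrarily large norm.

*Homogeneous algebras.* The best general bounds I know are those of Phillips [P3], summarised in [P5]. If $X$ is a compact $d$-manifold, some elements of $U_0(C(X,M_n))$ need at least about $d/n^2$ exponentials. For fixed $d$ and all sufficiently large $n$, four exponentials suffice.

### New results

**Theorem A.** *For every $r\in\{2,3,\dots\}\cup\{\infty\}$ there is a simple, separable, unital AH algebra $A$ with a unique tracial state such that $\operatorname{acer}(A)=r$. For each integer $k$ with $1\le k<r$, some element of $U_0(A)$ has distance at least $\sqrt2$ from $\operatorname{Exp}_k(A)$.*

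For a Hermitian vector bundle $E$, let $\Gamma(\operatorname{End}E)$ be the C\*-algebra of its continuous endomorphisms.

**Theorem B.** *Let $n\ge2$ and $k\ge1$.*

1. *If $E$ has rank $n$ over a compact metric space of covering dimension at most $(2n-2)(k-1)+1$, then $\operatorname{acer}\Gamma(\operatorname{End}E)\le k$.*
2. *There is a finite complex $C_{n,k}$ of dimension $(2n-2)k+1$ with $\operatorname{acer}C(C_{n,k},M_n)=k+1$.*
3. *For every compact manifold $X$ of dimension $d\ge2$,*
$$\left\lfloor\frac{d-2}{2n-2}\right\rfloor+1\ \le\ \operatorname{acer}C(X,M_n)\ \le\ \left\lfloor\frac{d-2}{2n-2}\right\rfloor+2 .$$

Part 3 replaces the lower bound of order $d/n^2$ by $d/(2n-2)$ and shows that this is sharp up to an absolute additive constant. Part 1 gives $\operatorname{cer}\le2+\varepsilon$ as soon as $n\ge(d+1)/2$.

### Method

Murray and Vozzo [MV] regard a family of loops over $Y$ as one object over $Y\times S^1$. They obtain their string classes by integrating characteristic classes over the circle. In their language, a factorisation $u=e^{ih_1}\cdots e^{ih_k}$ presents $u$ as the holonomy of a Higgs field that is a step function with $k$ steps.

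We apply this integration to loops in the sphere bundle of $E$. On paths of length less than $(k+\frac12)\pi$, the resulting class satisfies a monic equation of degree $k$ (Lemma 2.1). The link with exponential rank is Lemma 3.1: *up to a scalar phase, one exponential moves a unit section by at most $\pi$ in the path metric, whatever the norm of its logarithm.*

The obstruction survives the addition of any bundle $F$ with $e(F)^k\neq0$. We can therefore pass to a simple limit using Villadsen's twisted point evaluations [V]. That device was recently used for other problems by Elliott, Li and Niu [ELN] and by Toms [T]. The dimensions needed to keep $e(F)^k\ne0$ are exactly those for which Theorem B(1) gives $k+1$ factors.

Cohomology has rational coefficients throughout. Unit spheres carry the round metric $d$, of diameter $\pi$.

## 2. Integration over the circle

Let $B$ be a connected finite complex and let $F\to B$ be a Hermitian bundle of rank $f\ge0$. Let $e(F)$ be its Euler class, with $e(F)=1$ if $f=0$. Fix $n\ge2$ and put
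$$E=\mathbb C^n\oplus F,\qquad N=n+f .$$
Let $\xi,\eta$ be the first two standard basis vectors of $\mathbb C^n$, viewed also as sections of the unit sphere bundle $S(E)$.

Stereographic projection from $\xi$ identifies $S(E)$ with the fibrewise one-point compactification of the oriented real bundle $\mathbb R^{2n-1}\oplus F$. Let $\omega\in H^{2N-1}(S(E))$ be the image of the Thom class. It restricts to a generator on each fibre. The Thom class is multiplicative and restricts to the Euler class on the zero section, so
$$\omega|_{S^{2n-1}\times B}=\sigma\times e(F),\tag{1}$$
where $\sigma$ generates $H^{2n-1}(S^{2n-1})$.

A *family of loops* over a space $Y$ is a map $\lambda:Y\times S^1\to S(E)$ such that each loop $\lambda(y,\cdot)$ lies in a single fibre. Families of paths are defined in the same way. Put
$$s(\lambda)=\int_{S^1}\lambda^*\omega\in H^{2N-2}(Y),$$
where the integral is the slant product with $[S^1]$. This class is natural in $Y$ and invariant under homotopy. It is additive under concatenation, because the pinch map $S^1\to S^1\vee S^1$ sends $[S^1]$ to the sum of the two fundamental classes.

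(When $F=0$, the pullback of $\sigma$ to $U(n)$ is a nonzero multiple of the transgression of $c_n$, which is a universal string class in [MV]. So $\omega$ is a twisted form of that class.)

Fix a path $\kappa$ from $\eta$ to $\xi$ in $S^{2n-1}$. For a family $\gamma$ of paths from $\xi$ to $\eta$, define $s(\gamma)=s(\kappa*\gamma)$. If $\lambda$ is a family of loops based at $\eta$ in the same fibres, then
$$s(\gamma*\lambda)=s(\gamma)+s(\lambda).\tag{2}$$

**Lemma 2.1.** *Let $p:Y\to B$ be continuous. Let $\gamma$ be a family of $L$-Lipschitz paths $\gamma_y:[0,1]\to S(E_{p(y)})$ from $\xi$ to $\eta$, where $L<(k+\frac12)\pi$ and $k\ge1$. Then there are $b_0,\dots,b_{k-1}\in H^*(B)$ with*
$$s(\gamma)^k=\sum_{j=0}^{k-1}p^*(b_j)\,s(\gamma)^j .$$

*Proof.* Let $\Omega$ be the space of paths from $\xi$ to $\eta$ in $S^{2N-1}$. By Serre's computation, $H^*(\Omega)=\mathbb Q[x]$, where $x\in H^{2N-2}(\Omega)$ is the cohomology suspension of a generator of $H^{2N-1}(S^{2N-1})$. We may thus take $x$ to be the class $s$ of the tautological family.

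For a large integer $m$, put $v_0=\xi$, $v_m=\eta$ and
$$M=\Big\{(v_1,\dots,v_{m-1})\in (S^{2N-1})^{m-1}:\ m\sum_{j=1}^m d(v_{j-1},v_j)^2<(k+\tfrac12)^2\pi^2\Big\}.$$
Joining consecutive points by minimal geodesics embeds $M$ in $\Omega$.

We use the Morse theory of the energy [M, §§16–17]. The geodesics from $\xi$ to $\eta$ are nondegenerate. There is one for each $j\ge0$, of length $(j+\frac12)\pi$ and index $j(2N-2)$. Hence $M$ has the homotopy type of a complex with one cell in each dimension $j(2N-2)$ for $0\le j<k$. Up to homotopy, $\Omega$ is obtained from $M$ by attaching the cells with $j\ge k$. All cells have even dimension, so $1,x,\dots,x^{k-1}$ restrict to a basis of $H^*(M)$.

The structure group $U(f)$ of $E$ fixes $\xi$ and $\eta$, so it acts on $M$. Let $\mathcal M\to B$ be the associated bundle, and let $\gamma^{\rm taut}$ be its tautological family of paths. By the Leray–Hirsch theorem, $H^*(\mathcal M)$ is free over $H^*(B)$ on the classes $s(\gamma^{\rm taut})^j$, $0\le j<k$. So $s(\gamma^{\rm taut})$ satisfies an equation of the required form.

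The points $v_j=\gamma_y(j/m)$ satisfy $m\sum d(v_{j-1},v_j)^2\le L^2$. They therefore define a map $Y\to\mathcal M$ over $B$. The corresponding broken geodesic is pointwise within $2L/m<\pi$ of $\gamma_y$. Moving along minimal geodesics gives a homotopy, with fixed endpoints, from $\gamma$ to the pullback of $\gamma^{\rm taut}$. Pulling back the equation proves the lemma. ∎

## 3. The lower bound

Let $\alpha,\beta$ be unit sections of a Hermitian bundle over a compact space $X$. Let $D(\alpha,\beta)\in[0,\infty]$ be the infimum of all $L$ for which there is a homotopy of unit sections from $\alpha$ to $\beta$ that is $L$-Lipschitz in $t\in[0,1]$ at each point of $X$.

The function $D$ satisfies the triangle inequality and is invariant under unitary endomorphisms. If $\alpha(x)\ne-\beta(x)$ for all $x$, then minimal geodesics give
$$D(\alpha,\beta)\le\max_x d(\alpha(x),\beta(x))<\pi.\tag{3}$$

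**Lemma 3.1.** *Let $\alpha$ be a unit section and $h$ a self-adjoint endomorphism. Put $a=\langle h\alpha,\alpha\rangle\in C(X,\mathbb R)$. Then $D(\alpha,e^{-ia}e^{ih}\alpha)\le\pi$.*

*Proof.* Replacing $h$ by $h-a$, we may assume $\langle h\alpha,\alpha\rangle=0$. For $\delta>0$ put
$$\beta_\delta=e^{\delta h}\alpha/\|e^{\delta h}\alpha\|,$$
where the norm is taken pointwise. We claim that $\beta_\delta$ is nowhere equal to $-e^{ih}\alpha$.

Otherwise $e^{\delta h}\alpha=-c\,e^{ih}\alpha$ at some point, with $c>0$. Then $e^{\delta\lambda}=-c\,e^{i\lambda}$ for each eigenvalue $\lambda$ of $h$ in whose eigenspace $\alpha$ has a nonzero component. Taking absolute values shows that there is only one such $\lambda$. Since $\langle h\alpha,\alpha\rangle=0$, it is $\lambda=0$. This gives $1=-c$, a contradiction.

By (3), $D(\beta_\delta,e^{ih}\alpha)<\pi$. Also $\beta_\delta\to\alpha$ uniformly as $\delta\to0$, so $D(\alpha,\beta_\delta)\to0$. The triangle inequality completes the proof. ∎

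### The test unitary

Fix $n\ge2$ and $k\ge1$. The group $\pi_{2n-2}(U(n-1))$ is finite. By the homotopy sequence of $U(n-1)\to U(n)\to S^{2n-1}$, there is a based map $g:S^{2n-1}\to U(n)$ such that $v\mapsto g(v)\eta$ has nonzero degree. Write $S^{2n-1}=S^{2n-2}\wedge S^1$ with $S^1=[0,1]/\{0,1\}$. Put
$$Z=(S^{2n-2})^k,\qquad \ell(z,t)=g(z_1\wedge t)\cdots g(z_k\wedge t).$$
The class
$$w=\int_{S^1}(\ell\eta)^*\sigma\in H^{2n-2}(Z)$$
is nonzero on each of the $k$ coordinate spheres. So $w=\sum_j c_jx_j$, where the $x_j$ are the standard generators and all $c_j\neq0$. Hence
$$w^k=k!\,c_1\cdots c_k\,x_1\cdots x_k\ne0.\tag{4}$$

Let $C_{n,k}=(Z\times[0,1])/(Z\times\{0\})$ be the cone on $Z$. Choose $\rho\in U(n)$ with $\rho\xi=\eta$, and define
$$u_{n,k}[z,t]=\ell(z,t)\rho .$$
The cone is contractible and $U(n)$ is connected, so $u_{n,k}\in U_0(C(C_{n,k},M_n))$. Note that $u_{n,k}\xi=\eta$ at $t=0$ and at $t=1$.

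**Proposition 3.2.** *Suppose $e(F)^k\ne0$ in $H^*(B)$, and pull $E=\mathbb C^n\oplus F$ back to $C_{n,k}\times B$. Let $U\in\Gamma(\operatorname{End}E)$ be a unitary with $U\xi=u_{n,k}\xi$. Then $\|U-V\|\ge\sqrt2$ for all $V\in\operatorname{Exp}_k(\Gamma(\operatorname{End}E))$.*

*Proof.* Suppose $\|U-V\|<\sqrt2$. Applying Lemma 3.1 to each factor of $V$ in turn gives a continuous real function $\theta$ with $D(\xi,e^{-i\theta}V\xi)\le k\pi$. The angle between $U\xi$ and $V\xi$ is everywhere less than $\pi/2$. By (3),
$$D(\xi,e^{-i\theta}U\xi)<(k+\tfrac12)\pi .$$

We next remove the phase at the two ends of the cone. Let $P$ be the projection onto $\mathbb C\xi$. The unitary $P+e^{i\theta}(1-P)$ fixes $\xi$ and sends $e^{-i\theta}U\xi$ to
$$\zeta=(e^{-i\theta}P+1-P)U\xi .$$
Hence $D(\xi,\zeta)<(k+\frac12)\pi$. Since $P\eta=0$, we have $\zeta=\eta$ at $t=0,1$.

Replacing $\theta$ by $\tau\theta$ for $0\le\tau\le1$ gives a homotopy between $\zeta$ and $U\xi$ that is fixed at $t=0,1$. By (1), the family of loops $\lambda_{z,b}(t)=\zeta([z,t],b)$ over $Z\times B$ therefore has
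$$s(\lambda)=w\times e(F).$$

Choose a family $\gamma$ of $L$-Lipschitz paths from $\xi$ to $\zeta$ over $C_{n,k}\times B$, with $L<(k+\frac12)\pi$. Setting $t=0$ and $t=1$ gives two families $\gamma^0,\gamma^1$ of paths from $\xi$ to $\eta$ over $Z\times B$.

The family $\gamma^0$ lies over the cone point and does not depend on $z$. So $s(\gamma^0)=1\times b$ for some $b\in H^{2N-2}(B)$. Letting $t$ vary shows that $\gamma^1$ is homotopic, with fixed endpoints, to $\gamma^0*\lambda$. By (2),
$$s(\gamma^1)=1\times b+w\times e(F).$$

Lemma 2.1 applied to $\gamma^1$ now gives
$$\big(1\times b+w\times e(F)\big)^k=\sum_{j<k}(1\times b_j)\big(1\times b+w\times e(F)\big)^j .$$
Compare the Künneth components in $H^{(2n-2)k}(Z)\otimes H^*(B)$. On the right the component is zero. On the left it is $w^k\times e(F)^k$, which is nonzero by (4) and the hypothesis. This is a contradiction. ∎

## 4. The upper bound

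This section proves Theorem B(1). We shorten a long factorisation by a gradient flow. The index count is a discrete version of Bott's count for geodesics in $SU(n)$; see [M, §23]. The use of centre-stable manifolds to avoid unstable critical points follows [LSJR].

We need two standard theorems.

**Łojasiewicz's theorem [Lo].** A relatively compact forward orbit of the negative gradient flow of a real-analytic function, on a real-analytic Riemannian manifold, converges to a critical point.

**Centre-stable manifold theorem [S, Theorem III.7].** Let $z$ be a fixed point of a smooth local diffeomorphism $\Phi$. Suppose $d\Phi_z$ has exactly $q$ eigenvalues of modulus greater than $1$, counted with multiplicity. Then there are an open neighbourhood $O$ of $z$ and a $C^1$ submanifold of codimension $q$ that contains every point whose whole forward orbit lies in $O$.

### Logarithms

Let $\mathfrak h$ be the space of traceless self-adjoint $n\times n$ matrices, and put
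$$\operatorname{osc}(h)=\lambda_{\max}(h)-\lambda_{\min}(h),\qquad \Delta=\{h\in\mathfrak h:\operatorname{osc}(h)<2\pi\}.$$
The function $\operatorname{osc}$ is a conjugation-invariant norm on $\mathfrak h$, and $\|h\|\le\operatorname{osc}(h)$. For $|\alpha|<2\pi$ put $c(\alpha)=\frac{\alpha/2}{\sin(\alpha/2)}>0$, with $c(0)=1$.

**Lemma 4.1.**

(a) *The map $h\mapsto e^{ih}$ is an analytic diffeomorphism of $\Delta$ onto an open subset $e^{i\Delta}$ of $SU(n)$.*

(b) *Let $h(t)$ be a $C^1$ path in $\Delta$. Suppose that at some time $\frac{d}{dt}e^{ih}=i(e^{ih}b-ae^{ih})$ with $a,b\in\mathfrak h$. In an orthonormal eigenbasis of $h$ with eigenvalues $\lambda_p$,*
$$\dot h_{pq}=c(\alpha)\big(e^{i\alpha/2}b_{pq}-e^{-i\alpha/2}a_{pq}\big),\qquad\alpha=\lambda_p-\lambda_q .\tag{5}$$
*The right derivative of $\operatorname{osc}(h)$ equals $\langle(b-a)v,v\rangle-\langle(b-a)v',v'\rangle$ for some unit eigenvectors $v,v'$ of $h$ belonging to $\lambda_{\max},\lambda_{\min}$ respectively.*

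(c) *If $h_1,\dots,h_r\in\mathfrak h$ and $\sum_j\operatorname{osc}(h_j)<2\pi$, then $e^{ih_1}\cdots e^{ih_r}\in e^{i\Delta}$.*

*Proof.* The differential of $h\mapsto e^{ih}$ multiplies the $(p,q)$ entry by the divided difference
$$\frac{e^{i\lambda_p}-e^{i\lambda_q}}{\lambda_p-\lambda_q}=\frac{i\,e^{i(\lambda_p+\lambda_q)/2}}{c(\alpha)}\neq0 ,$$
where the right side also covers the case $\alpha=0$. This proves (5) and shows that the map is a local diffeomorphism.

Suppose $e^{ih}=e^{ih'}$ with $h,h'\in\Delta$. Both $h$ and $h'$ are functions of this unitary, so they commute. The eigenvalues of $h-h'$ lie in $2\pi\mathbb Z$ and sum to zero. Since $\operatorname{osc}(h-h')<4\pi$, they all vanish. This proves (a).

By (5), $\dot h$ and $b-a$ have the same compression to each eigenspace of $h$. The right derivative of $\lambda_{\max}$ is the largest eigenvalue of the compression of $\dot h$ to the top eigenspace, and similarly for $\lambda_{\min}$. This proves (b).

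For (c), follow the path from $1$ made of the arcs $e^{ih_1}\cdots e^{ih_{j-1}}e^{ith_j}$, $0\le t\le1$. Apply (b) with $a=0$ and $b=h_j$. As long as the path stays in $e^{i\Delta}$, its logarithm lies in the compact set $\{\operatorname{osc}\le\sum_j\operatorname{osc}(h_j)\}\subset\Delta$. So the path never leaves $e^{i\Delta}$. ∎

### The flow

Fix $m\ge2$. For $\mathbf h=(h_1,\dots,h_m)\in\Delta^m$, put $g_0=1$ and $g_j=e^{ih_1}\cdots e^{ih_j}$. By Lemma 4.1(a), the coordinates $(g_1,\dots,g_m)$ identify $\Delta^m$ with an open subset of $SU(n)^m$. With the conventions $h_0=h_1$ and $h_{m+1}=h_m$, consider the equation
$$\dot g_j=i\,g_j(h_{j+1}-h_j),\qquad 0\le j\le m.\tag{6}$$
Its flow $\Phi_t$ fixes the product $g_m$ and commutes with conjugation by $U(n)$. Its rest points are the tuples $(h,\dots,h)$.

Apply Lemma 4.1(b) to $e^{ih_j}=g_{j-1}^{-1}g_j$, with $a=h_j-h_{j-1}$ and $b=h_{j+1}-h_j$. The right derivative of $\operatorname{osc}(h_j)$ is then at most
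$$\operatorname{osc}(h_{j+1})+\operatorname{osc}(h_{j-1})-2\operatorname{osc}(h_j).$$
Therefore $\mu(\mathbf h)=\max_j\operatorname{osc}(h_j)$ does not increase along the flow. In particular, $\Phi_t$ is defined for all $t\ge0$, and forward orbits are relatively compact in $\Delta^m$.

Let $\mathcal E=\frac12\sum_j\operatorname{tr}(h_j^2)$. Consider a variation $\dot g_j=ig_jx_j$ with $x_j\in\mathfrak h$ and $x_0=x_m=0$. By (5), the derivative of $\mathcal E$ is
$$\sum_{j=1}^m\operatorname{tr}\big(h_j(x_j-x_{j-1})\big)=-\sum_{j=1}^{m-1}\operatorname{tr}\big((h_{j+1}-h_j)x_j\big).$$
So on each level set of $g_m$, equation (6) is the negative gradient flow of the analytic function $\mathcal E$ for the bi-invariant metric. By Łojasiewicz's theorem, every forward orbit converges to a rest point.

Fix $k\ge1$ and $\delta>0$, and put
$$W=\{\mathbf h\in\Delta^m:\mu(\mathbf h)<(2\pi k+\delta)/m\}.$$
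This set is open and forward invariant. Let $\Sigma$ be the set of points whose forward orbit never meets $W$. It is closed in $\Delta^m$ and invariant under conjugation.

**Lemma 4.2.** *The set $\Sigma$ is contained in a countable union of $C^1$ submanifolds of $\Delta^m$ of codimension at least $\nu=(2n-2)(k-1)+2$.*

*Proof.* An orbit in $\Sigma$ converges to a rest point $(h,\dots,h)$ with $m\operatorname{osc}(h)>2\pi k$. We show that the linearisation of (6) at any such point has at least $\nu$ positive eigenvalues.

Diagonalise $h$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Use coordinates $g_j=e^{ijh}e^{ix_j}$, where $x_0=0$, and restrict to the invariant subspace $x_m=0$. Fix $p<q$, and put $\alpha=\lambda_p-\lambda_q\in[0,2\pi)$ and $y_j=(x_j)_{pq}\in\mathbb C$. By (5), the linearised equation for these entries is
$$\dot y_j=c(\alpha)\big(e^{i\alpha/2}y_{j+1}-2\cos(\alpha/2)\,y_j+e^{-i\alpha/2}y_{j-1}\big),\qquad y_0=y_m=0 .$$
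For $1\le l<m$, the vector $y_j=e^{-ij\alpha/2}\sin(\pi lj/m)$ is an eigenvector with eigenvalue
$$2c(\alpha)\big(\cos(\pi l/m)-\cos(\alpha/2)\big).$$
This is positive exactly when $l<t_{pq}$, where $t_{pq}=m(\lambda_p-\lambda_q)/2\pi<m$.

Let $J(t)$ be the number of positive integers less than $t$, so that $J(t)\ge t-1$. Since $t_{1n}>k$, we have $J(t_{1n})\ge k$. For $1<p<n$ we have
$$J(t_{1p})+J(t_{pn})\ge t_{1n}-2>k-2,$$
so this sum is at least $k-1$. Each complex eigenvector contributes two real dimensions. The number of positive eigenvalues is therefore at least
$$2\big(k+(n-2)(k-1)\big)=\nu .$$

Apply the centre-stable manifold theorem to $\Phi_1$ at each such rest point $z$. This gives a neighbourhood $O_z$ and a submanifold $N_z$ of codimension at least $\nu$. Countably many of these neighbourhoods, say $O_{z_1},O_{z_2},\dots$, cover all such rest points. An orbit in $\Sigma$ eventually stays in one of them. Hence
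$$\Sigma\subset\bigcup_{j,r\in\mathbb N}\Phi_r^{-1}(N_{z_j}).$$
Each $\Phi_r$ is a diffeomorphism onto an open set, so these preimages are submanifolds of codimension at least $\nu$. ∎

### Proof of Theorem B(1)

Let $X$ be the base of $E$, so that $\dim X<\nu$. Let $u\in U_0(\Gamma(\operatorname{End}E))$ and $\delta>0$.

Write $u$ as a product of $m$ exponentials of self-adjoint elements of norm less than $\pi$. Adding trivial factors, we may assume $m=kr\ge2$ for an integer $r$. Subtracting normalised traces gives
$$u=e^{i\theta}e^{ih_1}\cdots e^{ih_m}.$$
Here $\theta\in C(X,\mathbb R)$, and $\mathbf h=(h_1,\dots,h_m)$ is a section of the bundle associated with $E$ with fibre $\Delta^m$. By conjugation invariance, $W$, $\Sigma$ and $\Phi_t$ are defined in every fibre.

*Step 1: an arbitrarily small perturbation of $\mathbf h$ avoids $\Sigma$.* Let $K\subset X$ be closed, with $E$ trivial near $K$. Since $\dim K<\nu$, a partition of unity approximates $\mathbf h|_K$ uniformly by a map into a finite union $\Pi\subset\mathfrak h^m$ of affine simplices of dimension less than $\nu$.

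By Lemma 4.2, the difference set $\Sigma-\Pi$ is covered by countably many $C^1$ images of manifolds of dimension less than $\dim\mathfrak h^m$. So it has measure zero. Translating the approximation by a small vector outside this set makes it avoid $\Sigma$ on $K$. By Tietze's theorem, the change extends to a small change of the section over $X$.

Taking values in $\Delta^m\setminus\Sigma$ over $K$ is an open condition on sections. We can therefore treat in turn finitely many such sets $K$ covering $X$. We choose the total perturbation so small that the product changes by less than $\delta$.

*Step 2: apply the flow.* Every value of the perturbed section eventually flows into $W$. Since $X$ is compact and $W$ is open and forward invariant, one time works for all points. We obtain a section $\mathbf h'$ with the same product and with $\operatorname{osc}(h'_j)<(2\pi k+\delta)/m$ everywhere.

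*Step 3: group the factors.* Put $h''_j=\frac{2\pi k}{2\pi k+\delta}\,h'_j$. Then $\|h''_j-h'_j\|<\delta/m$, so the product changes by less than $\delta$. Also $\operatorname{osc}(h''_j)<2\pi/r$.

Divide the factors into $k$ consecutive blocks of length $r$. By Lemma 4.1(c), the product of each block takes values in $e^{i\Delta}$. The logarithm on $e^{i\Delta}$ is continuous and commutes with conjugation, so each block is one exponential in $\Gamma(\operatorname{End}E)$. Absorbing the central factor $e^{i\theta}$ into the first block gives an element of $\operatorname{Exp}_k$ within $2\delta$ of $u$. ∎

### Proof of Theorem B(2) and (3)

Proposition 3.2, with $B$ a point and $F=0$, gives $\operatorname{acer}C(C_{n,k},M_n)\ge k+1$. Since $\dim C_{n,k}=(2n-2)k+1$, part 1 gives the reverse inequality. This proves part 2.

For part 3, put $q=\lfloor(d-2)/(2n-2)\rfloor$. Then $d\le(2n-2)(q+1)+1$, so part 1 gives the upper bound. The lower bound is trivial if $q=0$, so assume $q\ge1$.

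If $Z$ is a product of spheres, then $Z\times\mathbb R$ embeds in $\mathbb R^{\dim Z+1}$. This follows by induction from $S^a\times\mathbb R\cong\mathbb R^{a+1}\setminus\{0\}$. So the cone $C_{n,q}$ embeds in $\mathbb R^{(2n-2)q+2}$, and hence in $X$. Thus $C(C_{n,q},M_n)$ is a quotient of $C(X,M_n)$. Exponentials lift, so $\operatorname{acer}$ does not increase on passing to quotients. Part 2 now gives the lower bound. ∎

## 5. Simple algebras: proof of Theorem A

### The construction

We use an inductive system of the type introduced in [V]. It depends on positive integers $k_i$ and connected finite complexes $Y_i$, specified below.

Start with $X_1=Y_1$ and $E_1=\mathbb C^2$. Suppose $E_i\to X_i$ has been defined and has rank $n_i$. Fix a metric on $X_i$. Choose a nonempty finite set $S_i\subset X_i$ whose projection to $X_j$ is $1/i$-dense for every $j\le i$. Put
$$f_i=|S_i|\,n_i,\qquad n_{i+1}=n_i+f_i,\qquad X_{i+1}=X_i\times\mathbb{CP}^{k_if_i}\times Y_{i+1}.$$
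Let $L_i$ be the tautological line bundle of the new projective factor. Omitting pullbacks from the notation, define
$$E_{i+1}=E_i\oplus\bigoplus_{x\in S_i}(E_i)_x\otimes L_i\ \cong\ E_i\oplus L_i^{\oplus f_i}.$$
Put $A_i=\Gamma(\operatorname{End}E_i)$, and define injective unital \*-homomorphisms
$$\varphi_i:A_i\to A_{i+1},\qquad\varphi_i(a)=a\oplus\bigoplus_{x\in S_i}a(x)\otimes1_{L_i}.$$
The limit $A=\varinjlim A_i$ is a separable unital AH algebra.

*Simplicity.* A nonzero closed ideal of $A$ contains a nonzero element $a$ of some $A_j$. This element is nonzero on an open subset of $X_j$. For large $i$, some point of $S_i$ lies over that subset. The image of $a$ in $A_{i+1}$ is then nonzero in every fibre, so it generates $A_{i+1}$ as an ideal. Hence the ideal is $A$.

*Unique trace.* The tracial states of $A_i$ are the integrals of the normalised fibre trace $\hat a$ against probability measures on $X_i$. So $A$ has a tracial state, by compactness. We have
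$$\widehat{\varphi_i(a)}=\frac{n_i}{n_{i+1}}\,\hat a+\text{constant},\qquad \frac{n_i}{n_{i+1}}\le\frac12 .$$
The diameter of the range of $\hat a$ thus tends to zero along the system. All tracial states of $A$ therefore agree on every $A_i$.

*Exponentials in the limit.* Approximating each self-adjoint element separately shows that
$$\textstyle\bigcup_i\operatorname{Exp}_k(A_i)\text{ is dense in }\operatorname{Exp}_k(A),\qquad\bigcup_iU_0(A_i)\text{ is dense in }U_0(A).\tag{7}$$

### Finite rank $r=k+1$

Take $k_i=k$ for all $i$. Let $Y_1=C_{2,k}$, and let $Y_i$ be a point for $i>1$. Then $X_i=C_{2,k}\times B_i$ and $E_i=\mathbb C^2\oplus F_i$, where
$$B_i=\prod_{j<i}\mathbb{CP}^{kf_j},\qquad F_i=\bigoplus_{j<i}L_j^{\oplus f_j}.$$
We have
$$e(F_i)^k=\prod_{j<i}c_1(L_j)^{kf_j}\ne0 .$$
The image of $u_{2,k}\in U_0(A_1)$ in $A_i$ is the direct sum of $u_{2,k}$ and a unitary of $F_i$. By Proposition 3.2, it has distance at least $\sqrt2$ from $\operatorname{Exp}_k(A_i)$. By (7), its image in $U_0(A)$ has distance at least $\sqrt2$ from $\operatorname{Exp}_k(A)$, and so also from $\operatorname{Exp}_j(A)$ for $j\le k$.

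On the other hand, $\sum_{j<i}f_j=n_i-2$, so
$$\dim X_i=(2k+1)+2k(n_i-2)=(2n_i-2)k+1 .$$
Theorem B(1) gives $\operatorname{acer}(A_i)\le k+1$ for all $i$. By (7), $\operatorname{acer}(A)\le k+1$. Hence $\operatorname{acer}(A)=k+1$.

### Infinite rank

Take $k_i=i$ and $Y_i=C_{n_i,i}$. This is a valid recursion, because $n_i$ is determined before $Y_i$ is needed.

Fix $k\ge1$. Fixing all coordinates of $X_k$ other than the factor $Y_k$ gives a copy of $C_{n_k,k}$ on which $E_k$ is trivial. Restriction to it is a surjection $A_k\to C(C_{n_k,k},M_{n_k})$. Exponentials lift, so $u_{n_k,k}$ lifts to some $U\in U_0(A_k)$.

Let $i\ge k$. In $X_i$, fix the same coordinates as before, and also fix a point of each $Y_j$ with $k<j\le i$. The resulting closed subset is $C_{n_k,k}\times B$, and $E_i$ restricts on it to $\mathbb C^{n_k}\oplus F$, where
$$B=\prod_{k\le j<i}\mathbb{CP}^{jf_j},\qquad F=\bigoplus_{k\le j<i}L_j^{\oplus f_j}.$$
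Since $kf_j\le jf_j$ for these $j$, we have $e(F)^k\ne0$.

The image of $U$ restricts to the direct sum of $u_{n_k,k}$ and a unitary of $F$. Restriction is contractive and preserves products of $k$ exponentials. By Proposition 3.2, the image of $U$ has distance at least $\sqrt2$ from $\operatorname{Exp}_k(A_i)$. By (7), the same holds in $A$. As $k$ was arbitrary, $\operatorname{cer}(A)=\operatorname{acer}(A)=\infty$. ∎

## 6. What is not decided

For the examples with $\operatorname{acer}(A)=r<\infty$, the argument does not decide between $\operatorname{cer}(A)=r$ and $\operatorname{cer}(A)=r+\varepsilon$. It does not say which of the two values in Theorem B(3) occurs for a given manifold. It also leaves open whether a simple C\*-algebra of stable rank one can have large exponential rank.
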